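\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\V}{\boldsymbol V}
\newcommand{\s}{\mathfrak s}
\newcommand{\A}{\mathcal A}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title[Localization of sloped height functions at all temperatures]{On the localization of sloped height functions in $d\ge3$\\ at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

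\begin{abstract}
Sheffield conjectured that integer-valued $\nabla\phi$ height functions with convex interactions are localized at every slope in dimensions $d\ge3$. Adhikari, Gheissari and Peled proved this when the slope vanishes on two coordinates whose interactions are even and at sufficiently low temperature. We remove the restriction on the temperature: it suffices that these two interactions have a strict minimum at zero. In particular, an infinite stack of non-crossing two-dimensional surfaces is localized even when each surface on its own is rough.

We also prove localization at zero slope for every isotropic interaction, at some slopes with no vanishing coordinate, and for uniform homomorphisms $\Z^d\to\Z$ in every $d\ge3$. Finally, we show that the uniqueness that holds at low temperature can fail at intermediate temperature. The conjecture for general slopes remains open.
\end{abstract}

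\maketitle

\section{Introduction}

This paper concerns the existence of sloped states for integer-valued height functions when no small parameter is available. Let $\V=(V_i)_{1\le i\le d}$ be interactions $V_i:\Z\to\R\cup\{\infty\}$ such that
\begin{equation}\label{conv}\tag{Convexity}
\text{each $V_i$ is convex, and $V_i(k)\to\infty$ as $|k|\to\infty$.}
\end{equation}
This is assumed throughout. We study functions $\phi:\Z^d\to\Z$ with formal Hamiltonian
\[
H(\phi)=\sum_{x\in\Z^d}\sum_{i=1}^d V_i(\phi_{x+e_i}-\phi_x).
\]
We call $\V$ \emph{isotropic} if the $V_i$ are equal and even, and \emph{Lipschitz} if each is finite only on a bounded set. Four examples will recur.
\begin{enumerate}[label=(\alph*)]
\item The $|\nabla\phi|^p$ models: $V_i(k)=\beta|k|^p$ with $p\ge1$ and $\beta>0$. The case $p=2$ is the integer-valued Gaussian free field.
\item The $1$-Lipschitz model: $V_i(0)=0$, $V_i(\pm1)=\beta\ge0$, and $V_i=\infty$ elsewhere.
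\item Uniform homomorphisms: $V_i=0$ on $\{0,1\}$ and $V_i=\infty$ elsewhere. The function $f_x=2\phi_x-\sum_ix_i$ changes by $\pm1$ along each edge. It is flat when $\phi$ has slope $(\frac12,\dots,\frac12)$.
\item Non-crossing surfaces: $V_d$ is linear and increasing on $k\ge0$ and infinite on $k<0$. The restrictions of $\phi$ to the hyperplanes $\{x_d=m\}$ are then surfaces conditioned to stay ordered.
\end{enumerate}

Let $\mathfrak S^\circ$ be the set of $\s\in\R^d$ for which there are integers $k_i^-<\s_i<k_i^+$ with $V_i(k_i^\pm)<\infty$ for all $i$. A slope $\s$ is \emph{localized} if some Gibbs measure on height functions has an ergodic gradient of slope $\s$. For brevity, a \emph{phase} of slope $\s$ is an ergodic gradient Gibbs measure that minimizes the specific free energy at that slope. A phase is \emph{smooth} if it is the gradient of a Gibbs measure. Phases exist for every $\s\in\mathfrak S^\circ$, so if they are all smooth then $\s$ is localized.

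Sheffield \cite[Section 10.2.2]{Sh} conjectured that every slope is localized when $d\ge3$. The strongest result at non-zero slope that we know of is due to Adhikari, Gheissari and Peled \cite[Theorem 1.1]{AGP}. They assume that on two coordinates $j$ the slope vanishes, $V_j$ is even, and $V_j(1)-V_j(0)$ is at least a large constant $\beta_0(d)$. They conclude that the phase of slope $\s$ is unique and smooth. We replace their hypothesis by
\begin{equation}\label{two}\tag{2-coord$_0$}
\text{for two coordinates $j$:}\qquad \s_j=0,\quad V_j\text{ is even},\quad V_j(1)>V_j(0).
\end{equation}
This condition is unchanged when $\V$ is multiplied by a positive constant, so it places no restriction on the temperature.

\subsection{Main results}

\begin{thm}[Existence at all temperatures]\label{thm:main}
Let $d\ge3$ and $\s\in\mathfrak S^\circ$, and assume \eqref{two}. Then every phase of slope $\s$ is smooth, so $\s$ is localized. At least one phase is the gradient of a Gibbs measure under which
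\[
\sup_{x\in\Z^d}\E\big(\phi_x-\langle\s,x\rangle\big)^2<\infty .
\]
\end{thm}

Unlike its low-temperature counterpart, this statement is false for $d=2$, because of the roughening transition \cite{FS}.

The method needs reflection symmetries, and these do not have to come from vanishing coordinates. Let
\[
\mathcal R=\{\pm2e_i\}\cup\{\pm e_i\pm e_j:i\ne j\}.
\]

\begin{thm}[Other symmetric slopes]\label{thm:sym}
Let $d\ge3$ and $\s\in\mathfrak S^\circ$. Every phase of slope $\s$ is smooth in each of the following cases.
\begin{enumerate}
\item $\V$ is isotropic, and $\s$ has three zero coordinates or four equal coordinates.
\item $\V$ is the homomorphism model and $\s=(\frac12,\dots,\frac12)$.
\item $\V$ is the integer-valued Gaussian free field at any $\beta>0$, and $\langle\s,a\rangle\in\Z$ for two linearly independent $a\in\mathcal R$.
\end{enumerate}
\end{thm}

Part (1) settles the zero-slope case of the conjecture for isotropic interactions, including uniform Lipschitz functions on $\Z^3$. In $d=3$, part (3) covers the slopes $(\theta,\theta,\theta)$, $(0,\theta,\theta)$ and $(\frac12,\frac12,\theta)$ for every real $\theta$.

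When $\s$ has an irrational coordinate, the phase is unique by \cite{Sh}. For such slopes the whole conclusion of \cite[Theorem 1.1]{AGP} therefore holds under \eqref{two}. For rational slopes, the temperature assumption cannot be dropped from the uniqueness statement.

\begin{thm}[Non-uniqueness]\label{thm:nonuniq}
For every sufficiently large $d$ there is $\beta>0$ at which the $1$-Lipschitz model has at least two phases of slope zero.
\end{thm}

We do not prove the full conjecture. All our results need at least two reflection symmetries, and Theorem~\ref{thm:main} excludes $V_j(1)=V_j(0)$. Nor do we extend the results of \cite{AGP} on dominant heights and exponential decay.

\subsection{The applications to non-crossing surfaces and colorings}

Applying Theorem~\ref{thm:main} to example (d) at slope $(0,\dots,0,\theta)$ gives the following.

\begin{cor}
Let $D\ge2$, $p\ge1$, $\beta>0$ and $\theta>0$. There is a Gibbs measure on non-crossing $|\nabla\phi|^p$ surfaces $\phi^{(m)}:\Z^D\to\Z$, $m\in\Z$, with ergodic minimal gradient and $\sup_{m,v}\E(\phi^{(m)}_v-m\theta)^2<\infty$.
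\end{cor}

Homomorphisms modulo $3$ are proper $3$-colorings, and Theorem~\ref{thm:sym}(2) has the following consequence.

\begin{cor}\label{cor:col}
For every $d\ge3$, uniform proper $3$-colorings of $\Z^d$ admit more than one periodic Gibbs measure of maximal entropy.
\end{cor}

\subsection{Related work}

\subsubsection*{Zero slope}
In $d\ge3$, localization at all temperatures was known for interactions that can be compared with a real-valued field, such as $|\nabla\phi|^p$ with $p\le2$; see \cite{vEL} and the survey in \cite{AGP}. For uniform Lipschitz functions and homomorphisms on $\Z^d$, the results we know of require large $d$ \cite{Pe,PS}; see \cite{HS} for a recent account. Corollary~\ref{cor:col} was proved for large $d$ by Peled \cite{Pe} and by Galvin, Kahn, Randall and Sorkin \cite{GKRS}.

\subsubsection*{Non-zero slope}
Before \cite{AGP}, localization was known only at special integer slopes. We take from \cite{AGP} the plan of using reflection positivity only in the flat directions of a sloped torus, which they developed from \cite{SV}. We also follow their passage from gradients to heights.

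\subsubsection*{Uniqueness}
Sheffield \cite[Section 8.8]{Sh} gave an example of non-uniqueness for an interaction that is only $2\Z^3$-invariant. The interaction in Theorem~\ref{thm:nonuniq} is translation invariant and isotropic.

\subsection{Proof ideas}

\noindent\emph{Challenges.} At low temperature, a Peierls argument makes each flat two-dimensional layer rigid. At high temperature an isolated layer is rough, so localization has to come from the coupling in the sloped direction. There is no reflection positivity in that direction.

\smallskip\noindent\emph{Infrared bounds.} We prove an infrared bound, in the sense of \cite{FSS}, in the two flat directions. The usual proof needs $e^{-V_j}$ to be positive definite; we use the FKG inequality instead. The bound says that an average over $M$ layers fluctuates by at most $C\sqrt{J/M}$ over horizontal distances up to $2^J$. It gives nothing once $J\ge M$. With more symmetry, the diagonal reflections alone suffice. That argument rests on the spectral monotonicity used by Aizenman and Duminil-Copin \cite{ADC}; see also \cite{Qi} for a recent use of these reflections.

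\smallskip\noindent\emph{Layer averages rarely cross.} For the larger scales we use Sheffield's cluster swapping on two independent samples. Independence makes their empirical covariance over a large square small. We deduce that their layer averages can cross only if two distinct large clusters come close at many points. This is excluded by a two-arm estimate in the spirit of \cite{AKN,Hu}.

\smallskip\noindent\emph{Summing over scales.} The absence of crossings makes the layer averages behave like an orbit of a monotone circle map, as minimizers do in Aubry--Mather theory \cite{Ba}. The continued fraction of the slope then gives a summable bound on the contributions of the vertical scales. No Diophantine condition is needed.

\section{Background on gradient Gibbs measures}

We refer to \cite{Sh} and \cite[Section 2]{AGP} for the standard definitions. We normalize $V_i\ge0$, and fix $\s\in\mathfrak S^\circ$ and integers $k_i^\pm$ as above. For $x\in\Z^d$, $|x|$ is the $\ell^1$ norm. Unless called absolute, constants $C,c$ may depend on $d$, $\V$ and $\s$.

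\subsection{Sloped-periodic measures}

Let $\Lambda\subset\Z^d$ be a sublattice of finite index. For even $L$, choose $\s^L\in L^{-1}\Z^d$ with $\s^L\to\s$. Consider the functions $\phi:\Z^d\to\Z$ for which
\[
\psi_x:=\phi_x-\langle\s^L,x\rangle
\]
is a function on the torus $\mathbb T=\Z^d/L\Lambda$. The \emph{sloped-periodic measure} $\mu_L$ gives such a $\phi$, modulo constants, probability proportional to $e^{-H(\phi)}$, where $H$ is summed over the torus. By translation invariance, the increments of $\psi$ have mean zero. Write
\[
\gamma(x)=\E(\psi_x-\psi_0)^2 .
\]

Convexity gives $H(\phi\vee\phi')+H(\phi\wedge\phi')\le H(\phi)+H(\phi')$. Hence the FKG inequality \cite{FKG} holds once some heights are fixed or confined to bounded intervals.

\begin{lem}\label{lem:apriori}
For large $L$, we have $\gamma(x+y)\le\gamma(x)+\gamma(y)$, $\gamma(x)\le C|x|$, and
\begin{equation}\label{tail}
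\mu_L(|\psi_x-\psi_0|\ge t)\le C\exp\Big(-\frac{ct}{1+\E|\psi_x-\psi_0|}\Big).
\end{equation}
\end{lem}

\begin{proof}
These facts are essentially in \cite[Section 8.2]{Sh}. Fixing $\phi_x$ and applying FKG gives $\Cov(\psi_{x+y}-\psi_x,\psi_0-\psi_x)\ge0$, which is subadditivity.

By the four functions theorem \cite{AD}, the total weight of $\{\phi_0=k,\phi_x=l\}$ is log-supermodular in $(k,l)$. It depends only on $l-k$, so $\phi_x-\phi_0$ is log-concave. Then \eqref{tail} is the standard tail bound for log-concave laws on $\Z$.

The configuration $\lfloor\langle\s^L,x\rangle\rfloor$ has energy at most $C|\mathbb T|$, and summing along a spanning tree gives $\sum_\phi e^{-H(\phi)/2}\le e^{C|\mathbb T|}$. Thus $\E e^{H/2}\le e^{C|\mathbb T|}$, and $\E H\le C|\mathbb T|$ by Jensen's inequality. Since $V_i(k)\ge c|k|-C$, we get $\E|\psi_{e_i}-\psi_0|\le C$. Now \eqref{tail} gives $\gamma(e_i)\le C$, and subadditivity gives $\gamma(x)\le C|x|$.
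\end{proof}

Subsequential limits of $\mu_L$ therefore exist, and all moments of local increments converge. We call these limits \emph{limit states}, and for them we set $\psi_x=\phi_x-\langle\s,x\rangle$. They are translation-invariant gradient Gibbs measures with finite mean energy, and they satisfy Lemma~\ref{lem:apriori}. Since $\gamma(x)=o(|x|^2)$, almost every ergodic component of a limit state has slope $\s$.

\subsection{Ergodic minimal gradient Gibbs measures}

\begin{thm}[Sheffield \cite{Sh}]\label{thm:Sh}
Let $\s\in\mathfrak S^\circ$.
\begin{enumerate}
\item A phase of slope $\s$ exists. It is unique if some phase of slope $\s$ is not smooth, or if $\s$ has an irrational coordinate \textup{(Theorem 8.6.3, Corollary 8.7.6)}.
\item If $\V$ is isotropic or Lipschitz, every ergodic gradient Gibbs measure of slope $\s$ with finite specific free energy is a phase \textup{(Theorem 6.3.1)}.
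\item If $\Lambda=\Z^d$ and $\s^L=\lfloor L\s\rfloor/L$, almost every ergodic component of a limit state is a phase \textup{(Corollary 6.1.5, Lemmas 8.2.7--8.2.8)}.
\item If $\s$ is rational with least common denominator $n$, a smooth phase is the uniform mixture of the gradients of $n$ extremal Gibbs measures, and these gradients are translates of one another. Under each of these measures, the spatial average of $\psi$ is constant, and the law of $\psi$ is invariant under translation by any $x$ with $\langle\s,x\rangle\in\Z$ \textup{(Theorems 8.7.8--8.7.9)}.
\end{enumerate}
\end{thm}

Applying part (2) to the ergodic components of a limit state gives the following. It will let us combine reflections that require different tori.

\begin{lem}\label{lem:common}
Suppose that $\V$ is isotropic or Lipschitz and has only one phase of slope $\s$. Then every limit state, for any $\Lambda$ and $\s^L$, equals that phase.
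\end{lem}

\section{Reflection positivity and infrared bounds}

Write $\nabla_a\psi_x=\psi_{x+a}-\psi_x$. A limit state satisfies the \emph{infrared bound in direction $a\in\Z^d$} if there is $C$ such that, for all finitely supported $f$,
\begin{equation}\label{IR}\tag{IR}
\E\Big|\sum_xf(x)\nabla_a\psi_x\Big|^2\le C\sum_x|f(x)|^2 .
\end{equation}

\subsection{Reflection positivity preliminaries}

For $a\in\mathcal R$ and $t\in\Z$, let $P_t=\{x\in\Z^d:2\langle x,a\rangle=t\langle a,a\rangle\}$, and let $R_t$ be the reflection in this plane. Every edge lies in one plane or joins consecutive planes, and $P_t+a=P_{t+2}$.

Take $\Lambda=\Z^d$ if $a=\pm2e_i$, and $\Lambda=P_0\oplus\Z a$ otherwise. We call $a$ a \emph{mirror} of $\mu$ if $\mu$ is a limit of measures $\mu_L$ on these tori under which the law of the gradient of $\psi$ is invariant under every $R_t$.

On such a torus, $R_t$ fixes $P_t$ and the antipodal plane pointwise, and exchanges the two halves between them. Let $\mathcal F_t$ be generated by the height differences on the union of these two planes. Given $\mathcal F_t$, the two halves are independent and are mirror images in law. Hence $\E[F\,\overline{F\circ R_t}]\ge0$ for $F$ depending on one closed half. Moreover, for $x,y\in P_1$, FKG gives
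\begin{equation}\label{pos}
\E[\nabla_a\psi_{x-a}\nabla_a\psi_{y-a}]=2\,\E\Cov(\psi_x,\psi_y\mid\mathcal F_0)\ge0 .
\end{equation}
Both inequalities pass to $\mu$.

\begin{lem}\label{lem:spectral}
Let $a$ be a mirror of $\mu$, and let $g:P_0\to\mathbb C$ have finite support. The stationary sequence $Z_m=\sum_yg(y)\nabla_a\psi_{y+ma}$ has a spectral density $q$ with respect to $dt/2\pi$. For all $t,t'$,
\[
q(t)\le2\,\E|Z_0|^2\qquad\text{and}\qquad \sin^2(t'/2)\,q(t)\le q(t').
\]
\end{lem}

\begin{proof}
Let $c_m=-\E[Z_m\overline{Z_0}]$. The reflections $R_0$ and $R_{-1}$ send $Z_m$ to $-Z_{-m-1}$ and $-Z_{-m-2}$. So the matrices $(c_{m+m'+1})$ and $(c_{m+m'+2})$, indexed by $m,m'\ge0$, are positive semidefinite. Since $c_m$ is bounded, the Stieltjes moment theorem gives $c_m=\int_{[0,1]}\lambda^{m-1}\nu(d\lambda)$ for $m\ge1$, with $\nu\ge0$.

Letting $n\to\infty$ in $n^{-1}\E|Z_1+\dots+Z_n|^2\ge0$ gives $2\sum_{m\ge1}c_m\le\E|Z_0|^2$. Thus $q(t)=\E|Z_0|^2-2\sum_{m\ge1}c_m\cos mt$, and the first bound follows. Summing the series,
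\[
q(t)=q(0)+\int\frac{2(1+\lambda)(1-\cos t)}{(1-\lambda)(1-2\lambda\cos t+\lambda^2)}\,\nu(d\lambda).
\]
On $(0,\pi]$, the even function $q$ is non-decreasing and $q(t)/\sin^2(t/2)$ is non-increasing. Therefore $q(t)\le q(\pi)\le q(t')/\sin^2(t'/2)$.
\end{proof}

Since $\gamma(x)=o(|x|^2)$, there is a measure $S$ on $(\R/2\pi\Z)^d\setminus\{0\}$ such that $\E|\sum_xf(x)\psi_x|^2=\int|\hat f|^2dS$ whenever $\sum_xf(x)=0$. Let $S_a$ be the spectral measure of $\nabla_a\psi$ restricted to $P_0\oplus\Z a$. It is the image of $4\sin^2(\langle k,a\rangle/2)\,S(dk)$ under $k\mapsto(k',t)$, where $k'$ is the character of $P_0$ induced by $k$ and $t=\langle k,a\rangle$.

The $t$-marginal of $|\hat g(k')|^2S_a$ has density $q$, and $|\hat g|^2$ can be any translated Fej\'er kernel. So the second bound of Lemma~\ref{lem:spectral} gives
\[
\sin^2\big(\tfrac{t+\tau}2\big)\,S_a(dk',dt)\le S_a(dk',\tau+dt)\qquad\text{for all }\tau\in\R .
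\]
The $t$-marginal of $S_a$ has no atoms, so we may divide by the sine. For every Borel $F\ge0$ that depends on $k$ only through $(k',t)$, we obtain
\begin{equation}\label{shift}
\int F(k)\sin^2\big(\tfrac12\langle k,a\rangle\big)\,S(dk)\le\int F(k-\tau a)\,S(dk)\qquad\text{for all }\tau\in\R .
\end{equation}

\subsection{The infrared bound in one direction}

\begin{prop}\label{prop:IR}
Let $a$ be a mirror of $\mu$. Then \eqref{IR} holds in direction $a$ in each of these cases:
\begin{enumerate}
\item $a=2e_j$, $\s^L_j=0$, $V_j$ is even and $V_j(1)>V_j(0)$;
\item $V_i(k)=\beta k^2$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
On the torus, let $X_t=\sum_{x\in P_t}\psi_x$. It suffices to prove
\begin{equation}\label{plane}
\E(X_1-X_{-1})^2\le C|P_0| .
\end{equation}
Indeed, \eqref{pos}, \eqref{plane} and Fatou's lemma give $\sum_{y\in P_0}|\E[\nabla_a\psi_0\nabla_a\psi_y]|\le C$ under $\mu$. Hence $\E|Z_0|^2\le C\|g\|_2^2$ for every $g$. By Lemma~\ref{lem:spectral} with Fej\'er kernels, $S_a$ has a bounded density. This is \eqref{IR} for $f$ supported on $P_0\oplus\Z a$, which is enough because that lattice has index two.

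\emph{Case (1).} We reveal a random interval around each edge between $P_0$ and $P_1$. Let $\beta=V_j(1)-V_j(0)\in(0,\infty)$. For $x\in P_0$, let $G_x,G'_x$ be independent of each other and of $\psi$, with $\P(G=k)=(1-e^{-\beta})e^{-\beta k}$ for $k\ge0$. Set
\[
b_x=\min(\psi_x,\psi_{x+e_j})-G_x,\qquad b'_x=\max(\psi_x,\psi_{x+e_j})+G'_x,
\]
and fix the additive constant by $b_0=0$.

Conditioning on $(b,b')$ has two effects. It confines $\psi_x$ and $\psi_{x+e_j}$ to $[b_x,b'_x]$, and it replaces the interaction between them by $V_j(k)-\beta|k|$. This function is still convex, so FKG gives $\Cov(X_0,X_1\mid b,b')\ge0$. The conditional law is also invariant under $x_j\mapsto1-x_j$, so $\E[X_1-X_0\mid b,b']=0$. Therefore
\begin{align*}
\E(X_1-X_0)^2&\le\E\Var(X_1+X_0\mid b,b')\le\E\Big(X_1+X_0-\sum_x(b_x+b'_x)\Big)^2\\
&=\E\Big(\sum_x(G_x-G'_x)\Big)^2=2\Var(G)\,|P_0| ,
\end{align*}
and \eqref{plane} follows from the triangle inequality.

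\emph{Case (2).} The conditional mean $m_x$ of $\phi_x$ given all other heights is a strictly increasing function of the integer $\sum_{y\sim x}\phi_y$. The increments of this function are $2d$-periodic, so they are at least some $c>0$.

Let $Y=\sum_{x\in P_0}(m_x-\phi_x)$. Its terms are centered, have bounded variance, and are orthogonal at distinct non-adjacent sites. So $\E Y^2\le C|P_0|$. Given $\mathcal F_0$, the function $Y-cX_1$ is increasing, because each site of $P_1$ has a neighbor in $P_0$. By FKG, $\Var(Y\mid\mathcal F_0)\ge c^2\Var(X_1\mid\mathcal F_0)$. Together with \eqref{pos}, this gives \eqref{plane}.
\end{proof}

\subsection{Three-dimensional families of mirrors}

Let $\mathcal R_3$ be either $\{\pm e_i\pm e_j:1\le i<j\le3\}$ or $\{e_i-e_j:1\le i\ne j\le4\}$. These two sets are isometric. Let $\mathbb L$ be the rank-three lattice generated by $2\mathcal R_3$, and let $\bar S$ be the image of $S$ in the three-dimensional dual torus $\widehat{\mathbb L}$.

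\begin{prop}\label{prop:three}
Suppose that every $a\in\mathcal R_3$ is a mirror of $\mu$, and let $\gamma_*=\max_{a\in\mathcal R_3}\gamma(2a)$. There are an absolute constant $C$ and an absolute neighborhood $O$ of $0\in\widehat{\mathbb L}$ such that
\[
\bar S(dk)\le C\gamma_*|k|^{-2}dk\ \text{ on }O\setminus\{0\},\qquad \bar S(O^c)\le C\gamma_* .
\]
In particular, $\gamma$ is bounded on $\mathbb L$.
\end{prop}

\begin{proof}
For $a\in\mathcal R_3$ we have $\mathbb L\subset P_0\oplus\Z a$. So \eqref{shift} gives, for Borel $F\ge0$ on $\widehat{\mathbb L}$,
\begin{equation}\label{shift2}
\int F(k)\sin^2\langle k,a\rangle\,d\bar S\le4\int F(k-\tau a)\,d\bar S .
\end{equation}
Given $a_1\in\mathcal R_3$, complete it to a linearly independent triple in $\mathcal R_3$ with $\langle a_1,a_2\rangle=\langle a_1,a_3\rangle=1$. At $k=\frac\pi4a_1$, all three numbers $\sin^2\langle k,a_i\rangle$ are at least $\frac12$. Choose $O$ and $\delta>0$ so small that they are at least $\frac14$ on $O+\sum_i\tau_ia_i$ whenever $\tau_1-\frac\pi4,\tau_2,\tau_3\in[0,\delta]$. For $F$ supported in $O$, three applications of \eqref{shift2} give
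\[
\int F(k)\sin^2\langle k,a_1\rangle\,d\bar S\le C\int F\Big(k-\sum_i\tau_ia_i\Big)\sin^2\langle k,a_1\rangle\,d\bar S .
\]
Now average over $(\tau_i)$ and use $4\int\sin^2\langle k,a\rangle\,d\bar S=\gamma(2a)$. The right side becomes at most $C\gamma_*\int F\,dk$. Both bounds follow because $\sum_{a\in\mathcal R_3}\sin^2\langle k,a\rangle$ is at least $c|k|^2$ on $O$ and at least $c$ off $O$. Finally, $|k|^{-2}$ is integrable in three dimensions.
\end{proof}

\section{Rarity of crossings between layer averages}

This section and the next prove the following criterion, which involves no symmetry.

\begin{thm}\label{thm:crit}
Let $d\ge3$. If a limit state $\mu$ satisfies \eqref{IR} in two linearly independent directions $a_1,a_2\in\Z^d$, then $\sup_x\gamma(x)<\infty$.
\end{thm}

Fix such a $\mu$, and fix a coordinate vector $e$ outside the span of $a_1,a_2$. Constants may now depend on these choices. Put $\theta=\langle\s,e\rangle$ and
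\[
Q_j=\{m_1a_1+m_2a_2:0\le m_1,m_2<2^j\},\qquad \ell_M(x)=\frac1M\sum_{z=0}^{M-1}\psi_{x+ze}.
\]
Any two points of a square of side $2^j$ in $\Z^2$ are joined by a finitely supported unit flow of energy at most $Cj$. Copy this flow to $M$ layers with weight $1/M$ and apply \eqref{IR}. This gives
\begin{equation}\label{flow}
\E(\ell_M(x)-\ell_M(y))^2\le Cj/M\qquad\text{for }x,y\in Q_j .
\end{equation}
Since $\E(\ell_M(x)-\psi_x)^2\le CM$, the choice $M=\lceil\sqrt j\rceil$ yields
\begin{equation}\label{sqrtlog}
\gamma(x-y)\le C\sqrt j\qquad\text{for }x,y\in Q_j .
\end{equation}
Define
\[
\Gamma_J=1+\max\big\{\sqrt{\gamma(x+ze)}:x\in Q_{2J},\ 0\le z\le2J\big\},
\]
so that $\Gamma_J\le C\sqrt J$. The aim of this section is the following estimate.

\begin{prop}\label{prop:order}
There are $B_0,C$ such that the following holds. Let $B\ge B_0$, let $J\ge B^{60}$ be an integer, and suppose that $\Gamma_J\le B^{200}$. Then for some $j\in[J,2J]$, the layer averages $u(z)=|Q_j|^{-1}\sum_{x\in Q_j}\phi_{x+ze}$ satisfy
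\[
\E|u(n)-u(0)-p|\le|n\theta-p|+CB^{-3}\qquad\text{for all }1\le n\le J/B\text{ and }p\in\Z .
\]
\end{prop}

The variable $u(n)-u(0)-p$ has mean $n\theta-p$, so the proposition says that its sign is nearly deterministic. Fix $B$ and $J$ as in the statement.

\subsection{Choosing the horizontal scale}

For functions on $Q_j$, write $[f]$ for the average over $Q_j$, and $[f;g]=[fg]-[f][g]$. Primes denote an independent copy.

\begin{lem}\label{lem:overlap}
There is $j\in[J,2J]$ with $\E\big([\psi;\psi']^2\big)\le CJ^{-1}\log^2J$.
\end{lem}

\begin{proof}
Let $v_j=\E[\psi;\psi]$, computed on $Q_j$. By \eqref{sqrtlog}, $v_j\le C\sqrt j$. Tile $Q_j$ by translates of $Q_{j-m}$, and write $\psi-[\psi]=\zeta_1+\zeta_2$, where $\zeta_1$ is constant on each tile and $\zeta_2$ has mean zero on each tile. Then $\E[\zeta_2^2]=v_{j-m}$ and $\E[\zeta_1^2]=v_j-v_{j-m}$. In particular $v_j$ is non-decreasing.

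Take $m=\lceil\log_2J\rceil$. Since $\sum_{j=J}^{2J}(v_j-v_{j-m})\le mv_{2J}$, some $j\in[J,2J]$ has $v_j-v_{j-m}\le CmJ^{-1/2}$. For this $j$, write $[\psi;\psi']=[\zeta_1\zeta_1']+[\zeta_2\zeta_2']$. By Cauchy--Schwarz and independence,
\[
\E\big([\zeta_1\zeta_1']^2\big)\le(v_j-v_{j-m})^2\le Cm^2/J .
\]
By the Poincar\'e inequality on each tile, $\zeta_2'/|Q_j|$ is the divergence of a flow of energy at most $C4^{-m}[\zeta_2'^2]$. Since $[\zeta_2\zeta_2']=[\psi\zeta_2']$, applying \eqref{IR} conditionally on $\psi'$ gives $\E([\zeta_2\zeta_2']^2)\le C4^{-m}v_j\le C/J$.
\end{proof}

From now on $Q=Q_j$ for this $j$, and $1\le n\le J/B$.

\subsection{Cluster swapping}

We work on a torus of the sequence defining $\mu$, with $L$ large in terms of $J$. By convergence of moments, Lemma~\ref{lem:overlap} and the bounds expressed by $\Gamma_J$ hold there up to a factor $2$.

Let $o=-Je$ and $W=\lceil B\Gamma_J\rceil$. Under $\P$, let $\phi,\phi'$ have independent gradients of law $\mu_L$. Set $\phi'_o=0$, and let $\phi_o$ be independent and uniform on $\{-W,\dots,W\}$. Put $D=\phi-\phi'$, $\phi^\vee=\phi\vee\phi'$ and $\phi^\wedge=\phi\wedge\phi'$. Modulo a common constant, the pair has weight $e^{-H(\phi)-H(\phi')}\1\{|D_o|\le W\}$.

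For an edge $f=xy$ with $y=x+e_i$ and $D_xD_y>0$, set
\begin{align}
\Delta_f&=V_i(\phi'_y-\phi_x)+V_i(\phi_y-\phi'_x)-V_i(\phi_y-\phi_x)-V_i(\phi'_y-\phi'_x)\notag\\
&=\sum_{\phi^\wedge_x\le k<\phi^\vee_x}\ \sum_{\phi^\wedge_y\le l<\phi^\vee_y}V_i''(l-k),\label{Delta}
\end{align}
where $V_i''\ge0$ is the second difference. If $V_i$ takes infinite values, read \eqref{Delta} as a limit over finite convex functions increasing to $V_i$. Set $\Delta_f=0$ on all other edges.

Let $(U_f)$ be independent uniform variables on $[0,1]$, and call $f$ \emph{open} if $U_f<1-e^{-\Delta_f}$. The open edges split $\{D\ne0\}$ into \emph{clusters}, and $D$ has a constant sign $\sigma_K$ on each cluster $K$. Write $x\leftrightarrow y$ if $x$ and $y$ lie in the same cluster. Let $\A$ be generated by the open edges and by $(\phi^\vee,\phi^\wedge)$ modulo a common constant. Then
\begin{equation}\label{swap}
\text{given $\A$, the signs $\sigma_K$ are independent and uniform.}
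\end{equation}
This is the cluster swapping of \cite[Chapter 8]{Sh}. To check it, fix $(\phi^\vee,\phi^\wedge)$. An edge inside $\{D\ne0\}$ has some weight $w_=$ if the signs at its ends agree, and weight $w_{\ne}\le w_=$ otherwise. It therefore contributes $(w_=-w_{\ne})\1\{\text{signs agree}\}$ when open, and $w_{\ne}$ when closed. The weights of the other edges do not depend on the signs.

\subsection{A two-arm estimate}

For $x,y\in Q$, let
\[
\mathcal B_{xy}=\{x\leftrightarrow y,\ \ x+ne\leftrightarrow y+ne,\ \ y\not\leftrightarrow y+ne\},\qquad \pi=\frac1{|Q|^2}\sum_{x,y\in Q}\P(\mathcal B_{xy}).
\]

\begin{lem}\label{lem:twoarm}
For every $r\ge1$ there is $C_r$ with $\pi\le C_rB^{-r}$.
\end{lem}

\begin{proof}
For each $x\in Q$ we define a local map $\Phi_x$ that opens the segment $I_x=\{x+ze:0\le z\le n\}$ and closes no edge. We then bound the total influence of these maps.

\smallskip\noindent\emph{The map.} Let $\kappa(y)=\sum_i\min(k_i^-y_i,k_i^+y_i)$. There is $\eta>0$ with $\kappa(y)\le\langle\s^L,y\rangle-\eta|y|$ for large $L$. For a large integer constant $h_0$, define
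\[
g^+(y)=\max_{v\in I_x}\big(\phi^\vee_v+h_0+\kappa(y-v)\big),\qquad g^-(y)=\min_{v\in I_x}\big(\phi^\wedge_v-h_0-\kappa(v-y)\big).
\]
The increments of $g^\pm$ in direction $e_i$ lie in $[k_i^-,k_i^+]$.

Let $\eps>0$ be a small constant and $T_x=\{y:\dist(y,I_x)\le\eps J\}$. For small $\eps$ we have $o\notin T_x$. We take $B_0\ge1/\eps$, so that $n\le\eps J$. On $T_x$ put
\[
\delta^+=(g^+-\phi^\vee)^+,\qquad\delta^-=(\phi^\wedge-g^-)^+,\qquad \mathcal C_x=\sum_{y\in T_x}(1+\dist(y,I_x))(\delta^+_y+\delta^-_y).
\]
These are $\A$-measurable. Let $N_x$ consist of the support of $\delta^++\delta^-$ and its neighbors. If $\mathcal C_x\le\eps J$, then $N_x\subset T_x$ and $|N_x|\le(2d+1)\eps J$.

On the event $\mathcal E_x=\{\mathcal C_x\le\eps J,\ D\ge0\text{ on }N_x\}$, the map $\Phi_x$ replaces $(\phi,\phi')$ by $(\phi+\delta^+,\phi'-\delta^-)$ and halves $U_f$ on the edges of $I_x$. Off $\mathcal E_x$ it is the identity. On $\mathcal E_x$, the new heights on $N_x$ are $\phi\vee g^+$ and $\phi'\wedge g^-$.

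By \eqref{Delta}, open edges stay open. On $I_x$ the new heights equal $g^+$ and $g^-$. These have bounded increments and differ by at least $2h_0$. By \eqref{conv}, we can choose $h_0$ so that this forces $\Delta_f\ge1$ on $I_x$. Then all edges of $I_x$ become open.

\smallskip\noindent\emph{The cost is rarely large.} We have
\[
\delta_y^++\delta_y^-\le2\sum_{v\in I_x}\big(h_0+|\psi_y-\psi_v|+|\psi'_y-\psi'_v|-\eta|y-v|\big)^+ .
\]
By Lemma~\ref{lem:apriori}, each summand has $L^r$ norm at most $C_re^{-c_r\sqrt{|y-v|}}$. Hence $\|\mathcal C_x\|_r\le C_rn$, and
\begin{equation}\label{cost}
\P(\mathcal C_x>\eps J)\le C_r(\eps B)^{-r}.
\end{equation}

\smallskip\noindent\emph{Energy change and multiplicity.} An increment of the maximum or minimum of two functions lies between their increments. By convexity, $\Phi_x$ raises the energy of each affected edge by at most $C$, and the total energy by at most $C\eps J$. The original heights are determined by the new ones and by $(\delta^+,\delta^-)$. The number of such pairs with $\mathcal C_x\le\eps J$ is at most
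\[
e^{\eps J}\prod_y\big(1-e^{-1-\dist(y,I_x)}\big)^{-2}\le e^{\eps J+Cn}.
\]
Halving the $U_f$ contributes a factor at most $2^n$. So the image of $\P$ under $\Phi_x$ has a density $\rho_x\le e^{C\eps J}$ with respect to $\P$, where $C$ does not depend on $\eps$.

The density $\rho_x$ depends only on the variables in $T_x$, and $\Phi_x$ changes only those. If $T_x\cap T_y=\emptyset$, then $\E[\rho_x\rho_y]=\E[\rho_y\circ\Phi_x]=1$. Each $T_x$ meets at most $CJ^2$ others, so
\begin{equation}\label{rho}
\E\Big(\sum_{x\in Q}(\rho_x-1)\Big)^2\le CJ^2e^{C\eps J}|Q| .
\end{equation}

\smallskip\noindent\emph{Total influence.} Let $\Psi=|Q|^{-1}\sum_{y\in Q}\1\{y\leftrightarrow y+ne\}\in[0,1]$. Then $\Psi\circ\Phi_x-\Psi\ge|Q|^{-1}\sum_y\1\{\mathcal E_x\cap\mathcal B_{xy}\}$. Since $\mathcal B_{xy}$, $\mathcal C_x$ and $N_x$ are $\A$-measurable, \eqref{swap} gives
\[
\E\Big[\Psi\sum_x(\rho_x-1)\Big]=\sum_x\E[\Psi\circ\Phi_x-\Psi]\ge\frac{2^{-(2d+1)\eps J}}{|Q|}\sum_{x,y}\P(\mathcal B_{xy},\ \mathcal C_x\le\eps J).
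\]
Combining this with \eqref{cost}, \eqref{rho} and $|Q|\ge4^J$, we get $\pi\le C_r(\eps B)^{-r}+CJe^{C\eps J}2^{-J}$. Fix $\eps$ so that the last term is at most $C2^{-J/2}$. The lemma follows since $J\ge B$.
\end{proof}

\subsection{Concluding the proof}

Let $u,u'$ be the layer averages of two independent samples. For $c\in\Z$, define
\[
m_c=\min\big\{(u(0)+c-u'(0))^+,\ (u(n)+c-u'(n))^-\big\}.
\]
This is the margin by which $u+c$ crosses $u'$ between layers $0$ and $n$. Sums over all $c\in\Z$ depend only on the two gradients.

\begin{lem}\label{lem:cross}
Under $\mu\otimes\mu$, we have $\E\sum_{c\in\Z}m_c\le CB^{-6}$.
\end{lem}

\begin{proof}
We first work under $\P$. For a function $f$ write $\tilde f_x=f_{x+ne}$. By \eqref{swap},
\[
\E\big([D][\tilde D]\bigm|\A\big)=\frac1{|Q|^2}\sum_{x,y\in Q}|D_xD_{y+ne}|\1\{x\leftrightarrow y+ne\}\ge0 .
\]
So the negative part of $[D][\tilde D]$ is bounded by its deviation from this conditional mean. Since $[D][\tilde D]=[D\tilde D]-[D;\tilde D]$,
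\begin{equation}\label{neg}
\E\Big(\big([D][\tilde D]\big)^-\Big)^2\le2\,\E\Var\big([D;\tilde D]\bigm|\A\big)+2\,\E\Var\big([D\tilde D]\bigm|\A\big).
\end{equation}

For the first term, use the identity
\[
[D;\tilde D]=[\psi+\psi';\tilde\psi+\tilde\psi']-2[\psi;\tilde\psi']-2[\psi';\tilde\psi].
\]
The first bracket on the right is $\A$-measurable. Each of the other two has the law of $[\psi;\psi']$. By Lemma~\ref{lem:overlap}, the first term of \eqref{neg} is at most $CJ^{-1}\log^2J$.

For the second term, write $[D\tilde D]=\sum_{K,K'}\sigma_K\sigma_{K'}r_{KK'}$, where
\[
r_{KK'}=\frac1{|Q|}\sum_{x\in Q}|D_x\tilde D_x|\1\{x\in K,\ x+ne\in K'\}.
\]
By \eqref{swap},
\[
\Var\big([D\tilde D]\bigm|\A\big)\le2\sum_{K\ne K'}r_{KK'}^2=\frac2{|Q|^2}\sum_{x,y\in Q}|D_x\tilde D_xD_y\tilde D_y|\1\{\mathcal B_{xy}\}.
\]
By \eqref{tail}, each of the four factors has $L^8$ norm at most $CW$. By H\"older's inequality, the second term of \eqref{neg} is at most $CW^4\sqrt\pi$.

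Now index $m_c$ by normalizing both samples to vanish at $o$. Averaging over the uniform value of $D_o$ in \eqref{neg} gives
\[
\E\sum_{|c|\le W}m_c^4\le CWJ^{-1}\log^2J+CW^5\sqrt\pi .
\]
Since $W\le CB\sqrt J$ and $J\ge B^{60}$, the first term is at most $CJ^{-2/5}\le CB^{-24}$. Since $W\le2B^{201}$, the second is at most $CB^{-24}$ by Lemma~\ref{lem:twoarm}.

For the remaining $c$, let $\Xi=\max_{z\in\{0,n\}}|u(z)-u'(z)|$. Then $m_c\le\Xi$, and $m_c=0$ unless $|c|<\Xi$. By \eqref{tail}, $\|\Xi\|_r\le C_r\Gamma_J$ for every $r$. Taking $r=1024$ below,
\[
\E\sum_{|c|>W}m_c^4\le3\,\E\big[\Xi^5\1\{\Xi>W\}\big]\le C_r\Gamma_J^5B^{-r}\le CB^{-24}.
\]
By Fatou's lemma, $\E\sum_cm_c^4\le CB^{-24}$ also holds under $\mu\otimes\mu$. For $0<t\le1$, at most two values of $c$ have $0<m_c<t$. Hence $\sum_cm_c\le2t+t^{-3}\sum_cm_c^4$. Take $t=B^{-6}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
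Let $X=u(0)$ and $Y=u(n)-p$. For $b\in[0,1)$, let $N^+(b)$ and $N^-(b)$ count the points of $b+\Z$ in $(X,Y]$ and in $(Y,X]$ respectively. These are functions of the gradient, and
\[
N^+(b)-N^-(b)=\lfloor Y-b\rfloor-\lfloor X-b\rfloor .
\]
By translation invariance, $X$ and $Y$ have the same law modulo $1$. So $\E N^+(b)-\E N^-(b)=\E(Y-X)=n\theta-p$ for every $b$. It follows that
\[
\E|Y-X|=\int_0^1\big(\E N^++\E N^-\big)\,db\le|n\theta-p|+2\Big(\int_0^1\E N^+\,\E N^-\,db\Big)^{1/2}.
\]
With an independent copy $(X',Y')$, the last integral equals
\[
\E\sum_{c\in\Z}\mathrm{Leb}\big((Y+c,X+c]\cap(X',Y']\big).
\]
The intersection lies in both $(X',X+c]$ and $(Y+c,Y']$, so its length is at most $m_c$. Lemma~\ref{lem:cross} completes the proof.
\end{proof}

\section{Constructing height function Gibbs measures}

\subsection{Summing over vertical scales}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
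The letters $M,N,B$ denote powers of two. Let
\[
\eps_M=\|\ell_{2M}(0)-\ell_M(0)\|_1=\tfrac12\|\ell_M(Me)-\ell_M(0)\|_1,\qquad\Sigma_M=1+\sum_{M'<M}\eps_{M'}.
\]
By Lemma~\ref{lem:apriori}, $\Sigma_M\le C\sqrt M$. We will show that $\Sigma_M$ is bounded.

\smallskip\noindent\emph{Step 1: $\Sigma$ controls $\Gamma$.} We have $\|\psi_x-\ell_M(x)\|_1\le\Sigma_M$, and hence $\|\psi_{Me}-\psi_0\|_1\le2\Sigma_{2M}$. For $0\le z\le M$, the difference $\ell_M(ze)-\ell_M(0)$ is $1/M$ times a sum of $z$ translates of $\psi_{Me}-\psi_0$. So $\|\psi_{ze}-\psi_0\|_1\le4\Sigma_{2M}$. For $x\in Q_{2J}$, \eqref{flow} gives $\|\psi_x-\psi_0\|_1\le2\Sigma_M+C\sqrt{J/M}$. Passing to $L^2$ by \eqref{tail},
\begin{equation}\label{GammaSigma}
\Gamma_J\le C\Sigma_M\qquad\text{whenever }4J\le M .
\end{equation}

\smallskip\noindent\emph{Step 2: choice of parameters.} Write $\|t\|$ for the distance from a real number $t$ to $\Z$, and let $\alpha(N)=\min\{\|n\theta\|:N/2\le n\le N\}$. Let $B(M)$ be the largest $B\le M^{1/100}$ with $\alpha(M/B^2)\le B^{-3}$; note that $B=1$ always qualifies. We claim that
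\begin{equation}\label{sumB}
\sum_MB(M)^{-1/2}\le C .
\end{equation}
Let $q\le N<q'$ be consecutive denominators of the convergents of $\theta$, with $q'=\infty$ if the expansion ends at $q$. Then $\|q\theta\|\le1/q'$. Taking the largest multiple of $q$ up to $N$ gives $\alpha(N)\le N/(qq')$.

So $\alpha(N)>1/A$ forces $q<A$ and $q'/A<N<q'$. The denominators grow at least geometrically, so at most $C\log^2(2A)$ powers of two $N$ have this property. If $B(M)=B$, then either $M<(2B)^{100}$ or $\alpha(M/4B^2)>(2B)^{-3}$. Thus each value $B$ is taken at most $C\log^2(2B)$ times, which proves \eqref{sumB}.

Let $q_*$ be a large denominator of a convergent if $\theta$ is irrational, and any large integer otherwise. Then $\alpha(N)\le1/q_*$ for all $N\ge q_*$. Consequently
\begin{equation}\label{lowB}
B(M)\ge\tfrac12q_*^{1/50}\qquad\text{for all }M\ge q_*^2 .
\end{equation}
The constants below do not depend on $q_*$.

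\smallskip\noindent\emph{Step 3: one scale.} We claim that
\begin{equation}\label{onescale}
M\ge q_*^2\ \text{ and }\ \Sigma_M\le q_*^2\quad\Longrightarrow\quad\eps_M\le CB(M)^{-1/2}.
\end{equation}
Put $B=B(M)$, $J=M/B$ and $N=M/B^2$. Then $J\ge B^{99}$. By \eqref{GammaSigma} and \eqref{lowB}, $\Gamma_J\le C(2B)^{100}\le B^{200}$ when $q_*$ is large. So Proposition~\ref{prop:order} applies.

Let $\bar u(z)=u(z)-z\theta$ and $\delta(z)=\|\bar u(z)-\bar u(0)\|_1$. The function $\delta$ is subadditive, and the proposition gives
\[
\delta(n)\le2\|n\theta\|+CB^{-3}\qquad\text{for }n\le N .
\]
Choose $n\in[N/2,N]$ with $\|n\theta\|\le B^{-3}$, and write $M=kn+r$ with $0\le r<n$. Then $k\le2B^2$, so $\delta(kn)\le C/B$ and $\delta(M)\le\delta(kn)+\delta(r)\le C$. By \eqref{flow},
\[
\eps_M\le CB^{-1/2}+\Big\|\frac1M\sum_{z=0}^{M-1}\big(\bar u(z+M)-\bar u(z)\big)\Big\|_1 .
\]
The sum equals
\[
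\sum_{z=0}^{M-1}\big(\bar u(z+M)-\bar u(z+r)\big)+\sum_{z=0}^{r-1}\big(\bar u(z+M)-\bar u(z)\big).
\]
So the norm is at most $\delta(kn)+\frac rM\delta(M)\le C/B$. This proves \eqref{onescale}.

\smallskip\noindent\emph{Step 4: induction.} At the first $M\ge q_*^2$ we have $\Sigma_M\le Cq_*$. As long as $\Sigma_M\le q_*^2$, the bounds \eqref{onescale} and \eqref{sumB} give $\Sigma_{2M}\le Cq_*+C$. This is again at most $q_*^2$ when $q_*$ is large. Hence $\Sigma_M$ is bounded, and by \eqref{GammaSigma} so is $\Gamma_J$.

Thus $\gamma$ is bounded on $\Z a_1$, on $\Z a_2$, and on $\Z e$ for every coordinate vector $e$ outside their span. These generate a subgroup of finite index, so subadditivity of $\gamma$ finishes the proof.
\end{proof}

\subsection{From gradients to heights}

As in \cite{Sh,AGP}, we fix the additive constant with a variable that is measurable at infinity.

\begin{lem}\label{lem:lift}
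Let $\mu$ be a limit state, and suppose that $\gamma$ is bounded on a non-zero sublattice $\mathbb L$. Then almost every ergodic component of $\mu$ is the gradient of a Gibbs measure. If $\mathbb L=\Z^d$, this Gibbs measure can be chosen with $\sup_x\E\psi_x^2<\infty$.
\end{lem}

\begin{proof}
Let $A_m$ be the average of $\psi$ over a box of side $m$ in $\mathbb L$. The variables $\psi_0-A_m$ are bounded in $L^2$; let $F$ be a weak subsequential limit. Translating the box by $x\in\mathbb L$ changes $A_m$ by $O(|x|/m)$ in $L^2$. So the translates $F_x$ of $F$ satisfy $F_x-F=\psi_x-\psi_0$ for $x\in\mathbb L$.

By the ergodic theorem, $h=\lim_mA_m$ exists almost surely, and $(\psi_x-h)_{x\in\mathbb L}$ is stationary and square integrable. The same then holds for almost every ergodic component. The variable $h$ increases by $1$ when $\phi$ does, and is unaffected by changing finitely many heights. Choose the representative of the gradient with $h\in[0,1)$. This choice commutes with resampling a finite set, so the resulting law is a Gibbs measure.
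\end{proof}

\section{Non-uniqueness and proofs of the main theorems}

\subsection{Proofs of the localization results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu$ be a limit state with $\Lambda=\Z^d$ and $\s^L=\lfloor L\s\rfloor/L$. For both coordinates $j$ in \eqref{two}, the vector $2e_j$ is a mirror of $\mu$. By Proposition~\ref{prop:IR}(1) and Theorem~\ref{thm:crit}, $\gamma$ is bounded. Lemma~\ref{lem:lift} and Theorem~\ref{thm:Sh}(3) give a smooth phase with the stated moment bound. By Theorem~\ref{thm:Sh}(1), all phases of slope $\s$ are then smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Suppose that a phase $\mu$ of slope $\s$ is not smooth. It is then the only phase of that slope, and by Lemma~\ref{lem:common} it equals every limit state. So we may choose $\Lambda$ and $\s^L$ separately for each mirror.

In cases (1) and (2), take $\s^L=\lfloor L\s\rfloor/L$. After permuting coordinates, every vector in one of the two sets $\mathcal R_3$ is a mirror of $\mu$. In case (1) this holds because $\langle\s^L,a\rangle=0$ and $\V$ is isotropic. In case (2) it holds because $\psi$ is uniform among functions on the torus with increments $\pm\frac12$. By Proposition~\ref{prop:three}, $\gamma$ is bounded on $\mathbb L$.

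In case (3), the energy on the torus is $\beta\sum_{x,i}(\nabla_{e_i}\psi_x)^2$ plus a constant. If $\langle\s,a\rangle\in\Z$, choose $\s^L$ with $\langle\s^L,a\rangle=\langle\s,a\rangle$. Then $\psi\mapsto\psi\circ R_t$ preserves both the energy and the integrality of $\phi$, so $a$ is a mirror. By Proposition~\ref{prop:IR}(2) and Theorem~\ref{thm:crit}, $\gamma$ is bounded.

In every case, Lemma~\ref{lem:lift} shows that $\mu$ is smooth, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:col}]
Apply Theorems~\ref{thm:sym}(2) and~\ref{thm:Sh}(4) to $f=2\psi$. We get a periodic Gibbs measure on homomorphisms under which the spatial average of $f$ is a constant. Its gradient has maximal entropy, because the minimal free energy is a convex function of the slope, symmetric about $(\frac12,\dots,\frac12)$.

Every proper $3$-coloring of $\Z^d$ lifts to a homomorphism, uniquely up to adding a multiple of $3$. Hence $f\bmod3$ and $(f+2)\bmod3$ are periodic Gibbs measures of maximal entropy. They differ because the coloring determines the spatial average of its lift modulo $3$.
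\end{proof}

\subsection{Failure of uniqueness}

The average height is an integer for large $\beta$. In high dimension it is close to a half-integer at $\beta=0$. Uniqueness would allow no passage from one to the other.

\begin{proof}[Proof of Theorem~\ref{thm:nonuniq}]
Suppose that for each $\beta>0$ there is only one phase $\mu_\beta$ of slope zero. By Lemma~\ref{lem:common}, Proposition~\ref{prop:three} applies to it, with $\mathbb L\subset2\Z^3$ and $\gamma_*\le4$. Let $A_m$ be the average of $\phi$ over a box $\mathbb B_m\subset\mathbb L$ of $m^3$ sites. The Fourier transform of the uniform measure on $\mathbb B_m$ tends to zero uniformly away from $0\in\widehat{\mathbb L}$. So the proposition gives absolute numbers $\delta_m\to0$ with
\begin{equation}\label{Am}
\|A_{m'}-A_m\|_2\le\delta_m\qquad\text{for all }m'\ge m .
\end{equation}

\smallskip\noindent\emph{The average height is an integer.} The variables $e^{2\pi iA_m}$ are functions of the gradient. By \eqref{Am}, they converge in $L^2$ to a tail-measurable limit. By Theorems~\ref{thm:main} and~\ref{thm:Sh}(4), $\mu_\beta$ is the gradient of an extremal measure, so this limit is a constant $z(\beta)$. By uniqueness, $\mu_\beta$ is invariant under $\phi\mapsto-\phi$. Hence $z(\beta)=\pm1$.

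Any weak limit of $\mu_{\beta'}$ as $\beta'\to\beta\ge0$ is a translation-invariant gradient Gibbs measure at $\beta$ with $\gamma(x)\le|x|$. By Theorem~\ref{thm:Sh}(2), it is a mixture of phases of slope zero. So $\mu_\beta$ is continuous on $(0,\infty)$, and by \eqref{Am} so is $z$.

Comparing free energies with the flat configuration gives $\beta\,\mu_\beta(\phi_{e_i}\ne\phi_0)\le\log3$. With \eqref{Am}, this shows that $z(\beta)\to1$ as $\beta\to\infty$. Therefore $z\equiv1$.

Fix $m\ge2$ with $2\pi\delta_m\le\frac12$, and let $\mu_0$ be a weak limit of $\mu_\beta$ as $\beta\downarrow0$. Under $\mu_0$,
\begin{equation}\label{half}
\operatorname{Re}\E\,e^{2\pi iA_m}\ge\tfrac12 .
\end{equation}

\smallskip\noindent\emph{An entropy bound at $\beta=0$.} We use the method of Kahn \cite{Ka}; see \cite{Pe,PS} for much finer results. The measure $\mu_0$ maximizes entropy at slope zero. Independent heights in $\{0,1\}$ are admissible, so its entropy per site is at least $\log2$.

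Let $N_x$ be the set of values of $\phi$ on the neighbors of $x$, and let $N'_x$ be the set of values they allow at $x$. Call $x$ \emph{good} if $N_x=\{k,k+1\}$ for some $k$. Then $N'_x=N_x$. At all other sites, $|N_x||N'_x|\le3$.

Reduce $\phi$ modulo $5$ and add a uniform constant. This gives a stationary process with the same entropy. Apply Shearer's inequality to the odd sites, covered by the neighborhoods of the even sites, and then reveal the even sites. We obtain
\[
2\log2\le\frac{5\log2}{2d}+\E\log\big(|N_0||N'_0|\big).
\]
So a site fails to be good with probability at most $C/d$, where $C$ is absolute.

Suppose that adjacent sites $x,y$ are good and $N_x\ne N_y$. Resampling $\phi_x$ gives it the value in $N_x\setminus N_y$ with probability $\frac12$, and then $y$ is no longer good. So this event also has probability at most $C/d$.

Joining the sites of $\mathbb B_m$ by paths, we find that with probability at least $1-C_m/d$ they are all good and share the same set $\{k,k+1\}$. This event is determined by the odd sites. On it, the heights in $\mathbb B_m$ are conditionally independent and uniform on $\{k,k+1\}$, so
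\[
\E\big[e^{2\pi iA_m}\bigm|\text{odd sites}\big]=-\cos(\pi/m^3)^{m^3}\le0 .
\]
Hence $\operatorname{Re}\E\,e^{2\pi iA_m}\le C_m/d$. Since $m$ and $C_m$ do not depend on $d$, this contradicts \eqref{half} for large $d$.
\end{proof}

\end{document}
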